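\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ez}{\epsilon}
\newcommand{\avint}{\mathop{\rlap{\,--}\!\int}\nolimits}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{\Large\bf The sharp exponent in global second order estimates for singular $p$-Laplacian type equations with $p$ close to $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13.5cm}\small
\noindent{\bf Abstract.}\quad
Let $\Omega\subset\R^n$ be a bounded domain of class $W^{2-1/q,q}$, and let $A\in W^{1,q}(\Omega)$ be uniformly elliptic, where $q>n\ge2$. For $2-\ez_n<p<2$ we prove the estimate
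$$\|D[|Du|^{p-2}Du]\|_{L^q(\Omega)}\le C\|f\|_{L^q(\Omega)}\qquad\text{whenever}\quad q<\frac{12}{6-p-\sqrt{p^2+12p-12}}$$
for the equation $-\dv(\langle ADu,Du\rangle^{\frac{p-2}2}ADu)=f$ with zero Dirichlet or Neumann data. The bound on $q$ is optimal in every dimension. For $2<p<2+\ez_n$, the same proof gives the optimal integrability exponent of the Hessian of $p$-harmonic functions in every dimension. Both exponents are the planar ones of Iwaniec and Manfredi.
\end{minipage}
\end{center}

\section{Introduction}

The Calder\'on--Zygmund estimate for the Poisson equation $-\Delta u=f$ in a bounded smooth domain $\Omega\subset\R^n$, with zero Dirichlet or Neumann data, reads
\begin{equation}\label{lin}
\|D^2u\|_{L^q(\Omega)}\le C\|f\|_{L^q(\Omega)},\qquad 1<q<\infty .
\end{equation}
Write $A\in\mathcal E_L(\Omega)$ if $A(x)$ is a symmetric matrix with eigenvalues in $[1/L,L]$ for all $x\in\Omega$. When $q>n$, \eqref{lin} persists for $-\dv(ADu)=f$ under the assumptions
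\begin{equation}\label{ass}
A\in\mathcal E_L(\Omega)\cap W^{1,q}(\Omega),\qquad \partial\Omega\in W^{2-1/q,q};
\end{equation}
see \cite{GT,MS}. The last condition means that $\Omega$ is locally the epigraph of a $W^{2-1/q,q}$ function.

For the nonlinear equation
\begin{equation}\label{eq}
\mathcal L_{A,p}u:=-\dv\big(\langle ADu,Du\rangle^{\frac{p-2}2}ADu\big)=f\quad\text{in }\Omega,
\end{equation}
the counterpart of \eqref{lin} is an $L^q$ bound for the derivative of the stress $|Du|^{p-2}Du$. For $q=2$ it is due to Cianchi--Maz'ya \cite{CM} when $A=I$, and to Miao--Peng--Zhou \cite{MPZ} for Sobolev coefficients. Both results are global and cover all $1<p<\infty$. For $A=I$, the interior estimate is known for other exponents too. Guarnotta--Mosconi \cite{GM} obtained it for a given $q>2$ when $|p-2|$ is small in terms of $n$ and $q$. De Filippis--Kuusi--Mingione \cite{DKM} proved it for all $p$ and $1<q<2+\sigma_0(n,p)$. For $p>2$ it holds for all $1<q<\infty$; this is shown in \cite{Deg} by means of the $C^{p'}$ estimate, for which see Lee--Oh \cite{LO}.

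The singular case $p<2$ is different, because the estimate must fail for large $q$. Indeed, there is a $p$-harmonic function $U(x_1,x_2)$, odd in each variable and positive in the first quadrant, which is homogeneous of degree $1+\gamma$, where
$$\gamma=\frac{p+\sqrt{p^2+12p-12}}{6(p-1)};$$
see \cite{Ar}. Iwaniec--Manfredi \cite{IM} showed that no planar solution is less regular than $U$. For $p\ne2$ put
\begin{equation}\label{qstar}
s=\min\{1,p-1\},\qquad q_*=\frac2{1-s\gamma},\qquad\text{so that}\quad |p-2|\,q_*\to4\ \text{ as }p\to2 .
\end{equation}
Then $|DU|^{s-1}DU\notin W^{1,q_*}_{\rm loc}$. The question is whether dimensions $n\ge3$ bring a stronger obstruction. We show that they do not when $p$ is close to $2$. In the three theorems below, $\ez_n>0$ depends only on $n\ge2$.

\begin{thm}\label{thm:global}
Let $2-\ez_n<p<2$ and $n<q<q_*$. Let $\Omega\subset\R^n$ be a bounded domain and assume \eqref{ass}. Let $f\in L^q(\Omega)$, and let $u$ be a weak solution to \eqref{eq} with $u|_{\partial\Omega}=0$, or with $ADu\cdot\nu|_{\partial\Omega}=0$ and $\int_\Omega f=0$. Then $|Du|^{p-2}Du$ and $|\sqrt ADu|^{p-2}ADu$ belong to $W^{1,q}(\Omega)$, and
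\begin{equation}\label{main}
\|D[|Du|^{p-2}Du]\|_{L^q(\Omega)}+\|D[|\sqrt ADu|^{p-2}ADu]\|_{L^q(\Omega)}\le C\|f\|_{L^q(\Omega)}
\end{equation}
with $C$ independent of $u$ and $f$. For $q\ge q_*$ the conclusion is false under either boundary condition, already when $\Omega$ is the unit ball, $A=I$ and $f(x)=x_1x_2$.
\end{thm}

For $p>2$ the corresponding question concerns the Hessian itself. By Manfredi--Weitsman \cite{MW} and Dong--Peng--Zhang--Zhou \cite{DPZZ}, $p$-harmonic functions lie in $W^{2,2+\delta}_{\rm loc}$ for some $\delta>0$ when $p<3+\frac2{n-2}$. We find the exact exponent for $p$ close to $2$.

\begin{thm}\label{thm:hess}
Let $2<p<2+\ez_n$ and $n<q<q_*$. If $A\in\mathcal E_L(\Omega)\cap W^{1,q}(\Omega)$, then every weak solution to $\mathcal L_{A,p}u=0$ belongs to $W^{2,q}_{\rm loc}(\Omega)$. Consequently, for $t\ge1$, all $p$-harmonic functions in $n$ variables belong to $W^{2,t}_{\rm loc}$ if and only if $t<q_*$.
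\end{thm}

\begin{rem}\rm
(i) The number $\ez_n$ does not depend on $q$, $A$ or $\Omega$. It comes from compactness and is not explicit. We are not able to decide whether Theorem \ref{thm:global} holds for all $1<p<2$.

(ii) The closest earlier result is due to Oh \cite{Oh}, building on Lee--Lee \cite{LL}: for $p>2$ close to $2$, the optimal H\"older exponent of the gradient is $\gamma$ in every dimension. The analogous statement for $p<2$ is false. In each dimension $n\ge3$, Kauranen--Siltakoski \cite{KS} found solutions whose gradient vanishes at a point to an order less than $\gamma$; see also \cite{BDN}. By Theorem \ref{thm:global}, such points are too rare to affect the Sobolev exponent.
\end{rem}

We derive both theorems from a packing estimate for the balls on which the equation degenerates. A set is called $\rho$-separated if distinct points of it are at distance at least $\rho$.

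\begin{thm}\label{thm:pack}
Let $0<|p-2|<\ez_n$, $1\le q<q_*$ and $\Lambda\ge1$. There are $C,\delta>0$, depending on $n,p,q,\Lambda$, with the following property. Let $h$ be $p$-harmonic in $B_2$ with $|Dh|\le1$, let $0<\rho<1$, and let $Z\subset B_1$ be a $\rho$-separated set such that
\begin{equation}\label{deg}
|Dh(z)|\le\Lambda\osc_{B_\rho(z)}Dh\qquad\text{for all }z\in Z.
\end{equation}
Then
\begin{equation}\label{pack}
\sum_{z\in Z}\rho^{n-q}\sup_{B_\rho(z)}|Dh|^{sq}\le C\rho^\delta .
\end{equation}
\end{thm}

Theorem \ref{thm:pack} is proved in Section 2 from the key Lemmas \ref{key1} and \ref{key2}, which are established in Sections 3 and 4. Section 5 contains the proofs of Theorems \ref{thm:global} and \ref{thm:hess}. A matrix inequality is left to the Appendix.

Let us explain the new point. As in \cite{LL,Oh}, we follow the slow variation across scales of the quadratic part of $h$. As in the quantitative stratification of \cite{CNV}, we count balls according to the symmetry of a limiting polynomial. Together these two tools could only give the threshold $(1-o(1))q_*$ as $p\to2$. To reach $q_*$ itself, we weight each term of \eqref{pack} by the relative distance of $h$ from functions of two variables. The weighted sum contracts at a rate that does not deteriorate as $q\to q_*$. The reason is that the transversal derivatives of $h$ vanish on the critical set: either this costs the critical set a dimension, or these derivatives decay faster than $Dh$. What is left is the planar regime, where the exact solution is available. No a priori information on the size of the critical set is used.

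\section{Proof of Theorem \ref{thm:pack}}

In Sections 2--4 we write $\ez=|p-2|$. We assume that $0<\ez<\ez_n$, where $\ez_n$ is decreased finitely many times, and that $q_*-1\le q<q_*$. Matrices carry the Hilbert--Schmidt norm.

A $p$-harmonic function $h$ belongs to $C^1\cap W^{2,2}_{\rm loc}$ \cite{MW}, is smooth where $Dh\neq0$, and satisfies
\begin{equation}\label{nondiv}
\Delta h=(2-p)\Delta^N_\infty h\quad\text{a.e.},\qquad \Delta^N_\infty h:=\frac{\langle D^2h\,Dh,Dh\rangle}{|Dh|^2},
\end{equation}
with $\Delta_\infty^Nh=0$ where $Dh=0$. For small $\ez$ the right side is absorbed by the linear Calder\'on--Zygmund inequality; see \cite[Chapter 9]{GT} or the proof of \cite[Lemma 2.3]{Oh}. This gives, with $C=C(n)$,
\begin{equation}\label{int}
\sup_{B_r}|Dh|+r^{1/2}[Dh]_{C^{1/2}(B_r)}+r\Big(\avint_{B_r}|D^2h|^{2n}\Big)^{\frac1{2n}}\le C\Big(\avint_{B_{2r}}|Dh|^2\Big)^{\frac12}.
\end{equation}
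Hence, if $p_j\to2$ and $h_j$ are $p_j$-harmonic and locally bounded in $C^1$, a subsequence converges in $C^1_{\rm loc}$ to a harmonic function. It also converges in $W^{2,2}_{\rm loc}$, since $\Delta h_j\to0$ in $L^2_{\rm loc}$.

Let $h$ be a nonconstant $p$-harmonic function with bounded gradient in a domain $G$. Fix a radial $\phi\in C_c^\infty(B_1)$ with $\phi\ge0$ and $\int\phi=1$. For $B_r(x)\subset G$ define
$$\|g\|_{x,r}=\sup_{y\in G}\frac{r^{1/2}|g(y)|}{(r+|y-x|)^{3/2}},\qquad \mathbf H(x,r)=\int\phi(y)D^2h(x+ry)\,dy,$$
$$\Phi(x,r)=\max\big\{|\mathbf H(x,r)|,\tfrac12\|Dh\|_{x,r}\big\},\qquad \Psi(x,r)=\min_\Pi\|\Pi Dh\|_{x,r},$$
where $\Pi$ runs over the orthogonal projections of rank $n-2$. Thus $\Psi$ vanishes exactly when $h$ is locally a function of two fixed Euclidean coordinates. We have $\Psi\le2\Phi$ and, integrating by parts, $\Phi\le C(n)\|Dh\|_{x,r}$. The two quantities to be summed are
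$$W(x,r)=r^{n-(1-s)q}\Phi(x,r)^{sq},\qquad Y(x,r)=W(x,r)\frac{\Psi(x,r)}{\Phi(x,r)} .$$
If $B_{2r}(x)\subset G$, $|z-x|\le r$ and $0<\tau\le1$, then $\|g\|_{z,\tau r}\le3\tau^{-1}\|g\|_{x,r}$. Therefore
\begin{equation}\label{crude}
W(z,\tau r)\le CW(x,r),\qquad Y(z,\tau r)\le CY(x,r),\qquad C=C(n,p,q,\tau).
\end{equation}
By a \emph{$(\tau,\nu)$-net for $(x,r)$} we mean a $\tau r$-separated subset of $\overline B_r(x)$ on which $|Dh|\le\nu r\Phi(x,r)$. It has at most $C(n)\tau^{-n}$ points.

The first key lemma says that $Y$ contracts.

\begin{lem}\label{key1}
There are $\theta=\theta(n)\in(0,1)$ and $C=C(n,p,q)$ such that, if $B_{3r/\ez^2}(x)\subset G$ and $Z$ is a $(\theta,\nu)$-net for $(x,r)$, then
$$\sum_{z\in Z}Y(z,\theta r)\le\tfrac12Y(x,r)+C\nu W(x,r).$$
\end{lem}

The second says that $W$ contracts up to a multiple of $Y$.

\begin{lem}\label{key2}
For every $\tau>0$ that is small enough in terms of $n,p,q$, there is $K=K(n,p,q,\tau)\ge4$ such that, if $B_{Kr}(x)\subset G$ and $Z$ is a $(\tau,\nu)$-net for $(x,r)$, then
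$$\sum_{z\in Z}W(z,\tau r)\le\tfrac14W(x,r)+K\big[Y(x,r)+\nu W(x,r)\big].$$
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:pack}]
Since $\rho^n\#Z\le C$, H\"older's inequality reduces \eqref{pack} to the case $q\ge q_*-1$. Condition \eqref{deg} persists when $\rho$ is increased. After splitting $Z$ into boundedly many subsets, we may thus assume that $\rho=\theta^N$ for an integer $N$. We may also assume that $h$ is nonconstant. Take $G=B_2$.

Choose an integer $T\ge1$ such that Lemma \ref{key2} applies with $\tau=\theta^T$. Then choose $i_0$ with $\theta^{i_0}\max\{K,3\ez^{-2}\}\le1$. The estimate is trivial for $N\le i_0$. For $i_0\le i\le N$ let $Z_i$ be a maximal $\theta^i$-separated subset of $Z$, and put
$$W_i=\sum_{x\in Z_i}W(x,\theta^i),\qquad Y_i=\sum_{x\in Z_i}Y(x,\theta^i).$$
The balls $\overline B_{\theta^i}(x)$, $x\in Z_i$, cover $Z$. If $z\in Z$ lies in such a ball, then \eqref{deg} and \eqref{int} give
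$$|Dh(z)|\le C\Lambda\theta^{(N-i)/2}\,\theta^i\Phi(x,\theta^i).$$
Suppose $i+T\le N$, and set $\nu=C\Lambda\theta^{(N-i-T)/2}$. By \eqref{crude} and Lemma \ref{key1}, for $i\le l<i+T$ we have $W_{l+1}\le CW_l$ and $Y_{l+1}\le\frac12Y_l+C\nu W_l$. With Lemma \ref{key2} we arrive at
$$Y_{i+T}\le\tfrac12Y_i+C\nu W_i,\qquad W_{i+T}\le\tfrac14W_i+KY_i+K\nu W_i .$$
So $X_i=W_i+4KY_i$ satisfies
$$X_{i+T}\le(\tfrac14+C\nu)W_i+3KY_i\le\tfrac34X_i$$
as soon as $N-i\ge N_0(n,p,q,\Lambda)$. We start from $X_{i_0}\le C$ and use \eqref{crude} for the last $N_0$ scales. This yields $W_N\le C(3/4)^{N/T}$. Finally, $Z_N=Z$ and $\sup_{B_\rho(z)}|Dh|\le6\rho\Phi(z,\rho)$, so the left side of \eqref{pack} is at most $CW_N$.
\end{proof}

Both key lemmas are invariant under translations, dilations and multiplication of $h$ by constants. In their proofs we therefore take
\begin{equation}\label{norm}
x=0,\qquad r=1,\qquad h(0)=0,\qquad\Phi(0,1)=1 .
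\end{equation}
Then $|Dh(y)|\le2(1+|y|)^{3/2}$ in $G$. We also use the following observation. Suppose that $\|g_j\|_{0,1}\le c_1$, that $g_j\to g$ uniformly in $B_2$, and that $z_j\to z$ in $\overline B_1$. If $|g(y)|\le c_2|y-z|^\mu$ with $0<\mu\le\frac32$, then
\begin{equation}\label{lim}
\limsup_{j\to\infty}\|g_j\|_{z_j,\tau}\le\max\{c_2\tau^{\mu-1},\,6c_1\tau^{1/2}\}.
\end{equation}
The first term accounts for $|y|<2$. For $|y|\ge2$ one has $|y-z_j|\ge(1+|y|)/3$, which gives the second.

\section{Proof of key Lemma \ref{key1}}

We need three auxiliary lemmas. The first shows that $\mathbf H$ varies at speed $O(\ez)$. Let $\psi\in C^\infty_c(B_1)$ be the radial function with $D\psi(y)=-y\phi(y)$.

\begin{lem}\label{drift}
We have
\begin{equation}\label{dr}
r\partial_r\mathbf H(x,r)=(2-p)\int D^2\psi(y)\,\Delta_\infty^Nh(x+ry)\,dy .
\end{equation}
If \eqref{norm} holds and $B_{3/\ez^2}\subset G$, then $|\mathbf H(z,1)|\le1+C(n)\ez$ for $|z|\le1$.
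\end{lem}

\begin{proof}
Since $\Delta\psi=-\dv(y\phi)$, integration by parts gives
$$r\partial_r\mathbf H=\int\Delta\psi(y)D^2h(x+ry)\,dy=\int D^2\psi(y)\Delta h(x+ry)\,dy,$$
and \eqref{dr} follows from \eqref{nondiv}. Let $|x|\le1\le r\le\ez^{-2}$. By \eqref{int}, the mean of $|D^2h|$ over $B_r(x)$ is at most $Cr^{1/2}$. Differentiating the kernels in $x$, we get $|D_x\mathbf H(x,r)|\le Cr^{-1/2}$ and, from \eqref{dr}, $|\partial_rD_x\mathbf H(x,r)|\le C\ez r^{-3/2}$. Integration from $r=\ez^{-2}$ down to $r=1$ gives $|D_x\mathbf H(x,1)|\le C\ez$. As $|\mathbf H(0,1)|\le1$, the claim follows.
\end{proof}

The second lemma evaluates \eqref{dr} on quadratic polynomials. It is proved in the Appendix. For a symmetric matrix $H$ with $\tr H=0$ and $|H|=1$, set
$$\vartheta_H(y)=\frac{\langle H^3y,y\rangle}{|Hy|^2},\qquad a(H)=\int\big(H:D^2\psi\big)\,\vartheta_H\,dy .$$

\begin{lem}\label{matrix}
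If $H$ has rank $2$, then $a(H)=\frac12$. There is $\delta_0=\delta_0(n)\in(0,\frac12]$ such that $|4a(H)-2|\le k-2-\delta_0$ if $H$ has rank $k\ge3$.
\end{lem}

The third lemma gives compactness of directional derivatives, however small they are compared with $Dh$. Here and in Section 5 we use a standard fact.
\begin{itemize}
\item[(F)] Let $V$ be continuous and weakly differentiable in $\{V\ne0\}$, with $DV\in L^t(\{V\neq0\})$ for some $t\ge1$. Then $V\in W^{1,t}_{\rm loc}$, and $DV=0$ a.e.\ in $\{V=0\}$.
\end{itemize}
It follows by letting $\tau\to0$ in $(1-\tau/|V|)_+V$.

\begin{lem}\label{compact}
Let $p_j\to2$, and let $h_j$ be $p_j$-harmonic in domains exhausting $\R^n$. Suppose that $h_j\to P$ in $C^1_{\rm loc}$, where $P$ is a harmonic polynomial of degree exactly $2$. Let $\xi_j\in\R^n$ be any vectors for which $w_j=\xi_j\cdot Dh_j$ is locally uniformly bounded. Then a subsequence of $w_j$ converges locally uniformly to a harmonic function.
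\end{lem}

\begin{proof}
Write $I(y,r)=\avint_{B_r(y)}|Dh|^2$. We first recall the usual three-scale argument, which shows that for $p$-harmonic $h$ and small $\ez$,
\begin{equation}\label{three}
I(y,2r)\le8I(y,r)\quad\Longrightarrow\quad I(y,r)\le8I(y,r/2).
\end{equation}
If this were false, compactness would give a harmonic function in $B_2$ with $I(0,1)=1$, $I(0,2)\le8$ and $I(0,\frac12)\le\frac18$. But $I(0,r)=\sum_kc_kr^{2k}$ with $c_k\ge0$, so
$$0\ge I(0,2)-16I(0,1)+64I(0,\tfrac12)=\sum_kc_k(2^k-2^{3-k})^2>0 .$$

Fix $R$. The polynomial $P$ satisfies $0<I(y,2)\le4I(y,1)$ for all $y$. So for large $j$, \eqref{three} can be iterated for $h_j$ at every $y\in B_R$, starting from $r=1$. By \eqref{int},
$$\sup_{B_{2r}(y)}|Dh_j|\le C(n)\sup_{B_r(y)}|Dh_j|\qquad\text{for }y\in B_R,\ r\le\tfrac18 .$$
Let $Q\subset B_R$ be a cube of side $\ell\le c(n)$, and put $M_Q=\sup_Q|Dh_j|$. The last inequality and \eqref{int} give $[Dh_j]_{C^{1/2}(Q)}\le C\ell^{-1/2}M_Q$. Divide $Q$ into $m^n$ equal cubes, with $m=m(n)$ large. On one of them $|Dh_j|\ge M_Q/2$, and each of them, say $Q'$, has $M_{Q'}\ge c_0(n)M_Q$. By induction,
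$$\big|\{y\in Q:|Dh_j(y)|<\tfrac12c_0^iM_Q\}\big|\le(1-m^{-n})^i|Q|,\qquad i\ge1 .$$
Hence $\avint_Q|Dh_j|^{-\beta}\le CM_Q^{-\beta}$ for some $\beta=\beta(n)>0$. For large $j$, the weights $\sigma_j=|Dh_j|^{p_j-2}$ are therefore locally square integrable. They also satisfy the Muckenhoupt $A_2$ condition on these cubes with a constant $C(n)$.

By \eqref{int} and H\"older's inequality, $\sigma_j|D^2h_j|^2\in L^1_{\rm loc}(B_R)$. By (F), $\sigma_jDh_j\in W^{1,1}_{\rm loc}(B_R)$. So we may differentiate the equation, and $w_j$ is a weak solution, with locally finite weighted energy, to
$$\dv\Big(\sigma_j\Big[I+(p_j-2)\frac{Dh_j\otimes Dh_j}{|Dh_j|^2}\Big]Dw_j\Big)=0 .$$
By Fabes--Kenig--Serapioni \cite{FKS}, bounded solutions of such equations satisfy interior H\"older estimates that depend only on $n$, the $A_2$ constant and the ellipticity of the matrix in brackets. Thus a subsequence of $w_j$ converges locally uniformly. Outside $\{DP=0\}$ the coefficients converge locally uniformly to $I$, so the limit is harmonic there. The set $\{DP=0\}$ is empty or an affine subspace of codimension at least $2$, hence removable.
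\end{proof}

\begin{proof}[Proof of Lemma \ref{key1}]
Assume \eqref{norm}, so that $W(0,1)=1$ and $Y(0,1)=\Psi(0,1)$. If $\Psi(0,1)=0$, then $Y\equiv0$ and there is nothing to prove. It suffices to find $\theta,\nu_0,\ez_n$ depending only on $n$ such that
\begin{equation}\label{claim}
\sum_{z\in Z}Y(z,\theta)\le\tfrac12\Psi(0,1)\qquad\text{whenever }\nu\le\nu_0\Psi(0,1).
\end{equation}
Indeed, if $\nu>\nu_0\Psi(0,1)$, then the sum is at most $C\Psi(0,1)\le C\nu$ by \eqref{crude}.

Fix $\theta\le\frac1{144}$, to be chosen at the end. In the rest of the proof, constants depend only on $n$. Suppose that no $\nu_0,\ez_n$ work for this $\theta$. Then \eqref{claim} fails for data $p_j,q_j,h_j,Z_j$ with $\ez_j=|p_j-2|\to0$ and
$$|Dh_j|\le\Psi_j/j\ \text{ on }Z_j,\qquad\text{where }\Psi_j:=\Psi_j(0,1)=\|\Pi_jDh_j\|_{0,1}\in(0,2].$$
By \eqref{qstar}, $\ez_jq_j\to4$. Passing to a subsequence, we may assume the following: $p_j-2$ has a fixed sign; $\Pi_j\to\Pi$ and $\Psi_j\to\Psi_\infty$; the sets $Z_j$ have a fixed number of points and converge to a nonempty $\theta$-separated set $Z$; and $h_j\to P$ in $C^1_{\rm loc}\cap W^{2,2}_{\rm loc}$. For $z\in Z$ we denote by $z_j\in Z_j$ the point tending to $z$.

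By the growth bound, $P$ is a harmonic polynomial of degree at most $2$. Its Hessian $H$ satisfies $|H|\le1$, and $DP=0$ on $Z$. We have $\mathbf H_j(z_j,\theta)\to H$, and \eqref{lim} gives
\begin{equation}\label{half}
\limsup_{j\to\infty}\tfrac12\|Dh_j\|_{z_j,\theta}\le\tfrac12 .
\end{equation}
If $|H|<1$, then $\limsup\Phi_j(z_j,\theta)<1$. Since $s_jq_j\to\infty$, $(1-s_j)q_j$ is bounded and $\Psi_j(z_j,\theta)\le3\Psi_j/\theta$, we get $Y_j(z_j,\theta)/\Psi_j\to0$. This is a contradiction. Hence $|H|=1$, and $H$ has rank $k\ge2$.

\medskip\noindent{\bf The size of $W$.} By \eqref{half}, $\Phi_j(z_j,\theta)=|\mathbf H_j(z_j,\theta)|$ for large $j$, and this tends to $1$. Moreover $\Delta^N_\infty h_j\to\vartheta_H(\cdot-z)$ in $L^1_{\rm loc}$. So \eqref{dr} yields, uniformly in $\theta\le r\le1$,
$$r\partial_r\log|\mathbf H_j(z_j,r)|=(2-p_j)\big(a(H)+o(1)\big).$$
Together with Lemma \ref{drift}, this gives $\Phi_j(z_j,\theta)\le e^{C\ez_j}\theta^{(2-p_j)(a(H)+o(1))}$. Thus $\limsup W_j(z_j,\theta)$ is at most $C\theta^{n-4+4a(H)}$ if $p_j<2$, and at most $C\theta^{n-4a(H)}$ if $p_j>2$. In both cases
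\begin{equation}\label{W}
\limsup_{j\to\infty}W_j(z_j,\theta)\le C\theta^{\,n-2-|4a(H)-2|}.
\end{equation}

\noindent{\bf The size of $\Psi$.} The maps $w_j=\Pi_jDh_j/\Psi_j$ satisfy $\|w_j\|_{0,1}=1$. By Lemma \ref{compact}, a subsequence converges locally uniformly to a harmonic map $w$ with $|w(y)|\le(1+|y|)^{3/2}$. Hence $w$ is affine and $|Dw|\le C$. Also $w=0$ on $Z$. By \eqref{lim},
\begin{equation}\label{Psi1}
\limsup_{j\to\infty}\Psi_j(z_j,\theta)/\Psi_j\le C .
\end{equation}
The set $Z$ lies in the affine subspace $E=\{DP=0\}\cap\{w=0\}$, so $\#Z\le C\theta^{-\dim E}$. Put
$$\Sigma=\limsup_{j\to\infty}\ \Psi_j^{-1}\sum_{z\in Z}Y_j(z_j,\theta),$$
so that $\Sigma\ge\frac12$. We estimate $\Sigma$ in three cases, using \eqref{W}, \eqref{Psi1} and Lemma \ref{matrix}.

\medskip\noindent{\it Case $k\ge3$.} Here $\dim E\le n-k$, so $\Sigma\le C\theta^{k-2-|4a(H)-2|}\le C\theta^{\delta_0}$.

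\medskip\noindent{\it Case $k=2$ and $\dim E\le n-3$.} Here $\Sigma\le C\theta^{3-n}\theta^{n-2}=C\theta$.

\medskip\noindent{\it Case $k=2$ and $\dim E=n-2$.} We claim that \eqref{Psi1} improves to
\begin{equation}\label{Psi2}
\limsup_{j\to\infty}\Psi_j(z_j,\theta)/\Psi_j\le C\theta^{1/2},
\end{equation}
which gives $\Sigma\le C\theta^{2-n}\theta^{n-2}\theta^{1/2}=C\theta^{1/2}$.

Let $\Pi_0$ be the projection onto $\ker H$. The nonzero eigenvalues of $H$ are $\pm1/\sqrt2$, and $Dw$ vanishes on $\ker H$. So $w=B\,DP$ for a matrix $B$ with $|B|\le C$ and $B\Pi_0=0$. From $\Pi H=\Psi_\infty Dw$ we obtain $|\Pi(I-\Pi_0)|\le C_0\Psi_\infty$.

If $C_0\Psi_\infty>\frac12$, then \eqref{Psi2} follows by applying \eqref{lim} to $\Pi_0Dh_j$, which tends to $0$ locally uniformly. Suppose now that $C_0\Psi_\infty\le\frac12$. As $\Pi$ and $\Pi_0$ have the same rank,
$$|(I-\Pi)\Pi_0|^2=n-2-\tr(\Pi\Pi_0)=|\Pi(I-\Pi_0)|^2\le\tfrac14 .$$
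The matrix $S_j=\Pi_j-\Psi_jB$ agrees with $\Pi_j$ on $\ker H$. For large $j$ it therefore has $n-2$ singular values not less than $\frac14$. Hence there is an orthogonal projection $\Pi_j'$ of rank $n-2$ with $|\Pi'_j\xi|\le4|S_j\xi|$ for all $\xi\in\R^n$. Consequently
$$\Psi_j(z_j,\theta)\le4\|S_jDh_j\|_{z_j,\theta}=4\Psi_j\|w_j-B\,Dh_j\|_{z_j,\theta}.$$
Since $w_j-B\,Dh_j\to0$ locally uniformly, \eqref{Psi2} again follows from \eqref{lim}.

\medskip In every case $\frac12\le\Sigma\le C(n)\theta^{\delta_0}$. This is impossible if $\theta=\theta(n)$ is small enough.
\end{proof}

\section{Proof of key Lemma \ref{key2}}

Here $p$ is fixed. We use the following consequence of the hodograph method of \cite{IM}.

\begin{lem}\label{plane}
Let $\frac74<p<\frac73$ and $p\neq2$. Let $h$ be a nonconstant $p$-harmonic function in $\R^2$ with $Dh(0)=0$ and $|Dh(y)|\le C(1+|y|)^{3/2}$. Then $Dh$ is homogeneous of degree $\gamma$ and vanishes only at $0$.
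\end{lem}

\begin{proof}
The map $h_1-ih_2$ is $\kappa$-quasiregular with $\kappa=\max\{p-1,\frac1{p-1}\}<\frac43$; see \cite{IM,AIM}. By the Stoilow factorization it equals $F\circ\chi$, where $F$ is entire and $\chi$ is a $\kappa$-quasiconformal map of the plane. For large $|y|$ we have $|y|\le C|\chi(y)|^\kappa$. So $F$ has polynomial growth of order at most $3\kappa/2<2$, and is affine and nonconstant. Thus $Dh$ is a homeomorphism of $\R^2$.

Its inverse lies in $W^{1,2}_{\rm loc}$ and has the symmetric differential $(D^2h)^{-1}$ a.e. Hence the inverse is $D\varphi$ for some $\varphi\in C^1\cap W^{2,2}_{\rm loc}$, with $\varphi(\xi)=o(|\xi|)$ at $0$ and $\varphi(\xi)=O(|\xi|^{7/3})$ at infinity. In polar coordinates $(\varrho,\omega)$, equation \eqref{nondiv} becomes
$$\varphi_{\varrho\varrho}+(p-1)\big(\varrho^{-1}\varphi_\varrho+\varrho^{-2}\varphi_{\omega\omega}\big)=0 .$$
The $l$-th Fourier coefficient of $\varphi$ is a combination of the two powers $\varrho^\beta$ with $\beta^2+(p-2)\beta=(p-1)l^2$. Only exponents $1<\beta\le\frac73$ can occur, and they force $1<l^2<9$. So $l=\pm2$ and $\beta=1+1/\gamma$. Therefore $D\varphi$ is homogeneous of degree $1/\gamma$.
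\end{proof}

\begin{proof}[Proof of Lemma \ref{key2}]
Constants in this proof depend on $n,p,q$ but not on $\tau$. Suppose that for some $\tau<1$ the inequality fails with $K=j$, for every $j\ge4$, for data $h_j,Z_j,\nu_j$ satisfying \eqref{norm}. By \eqref{crude} its left side is bounded in $j$. Hence $\Psi_j(0,1)\to0$ and $\nu_j\to0$.

Along a subsequence, $h_j$ converges in $C^1_{\rm loc}$ to an entire $p$-harmonic function $h$ with $|Dh(y)|\le2(1+|y|)^{3/2}$. After a rotation, $h$ depends on two variables only. As before, $Z_j$ converges to a nonempty $\tau$-separated set $Z\subset\overline B_1$ on which $Dh=0$.

If $h$ is constant, then \eqref{lim} gives $\limsup\Phi_j(z_j,\tau)\le C\tau^{1/2}$. Since $\#Z\le C\tau^{-n}$,
$$\tfrac14\le\limsup_{j\to\infty}\sum_{z\in Z}W_j(z_j,\tau)\le C\tau^{q(3s/2-1)} .$$
If $h$ is not constant, Lemma \ref{plane} shows that $Z$ lies in an $(n-2)$-plane and that $|Dh(y)|\le C|y-z|^\gamma$ for $z\in Z$. Then \eqref{lim} gives $\limsup\Phi_j(z_j,\tau)\le C\tau^{\gamma-1}$, and
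$$\tfrac14\le C\tau^{2-n}\tau^{n-(1-s)q}\tau^{(\gamma-1)sq}=C\tau^{2-q(1-s\gamma)} .$$
Both exponents are positive, because $s>\frac23$ and $q<q_*$. So neither inequality can hold for small $\tau$.
\end{proof}

\section{Proofs of Theorems \ref{thm:global} and \ref{thm:hess}}

We pass from Theorem \ref{thm:pack} to the equation \eqref{eq} by approximation and a stopping time, in the spirit of Caffarelli \cite{Ca}. Related passages from homogeneous to inhomogeneous estimates for the stress appear in \cite{DKM,Deg}.

\begin{lem}\label{local}
Let $0<|p-2|<\ez_n$, $n<q<q_*$ and $A\in\mathcal E_L(\Omega)\cap W^{1,q}(\Omega)$. Let $f\in L^q(\Omega)$, with $f=0$ if $p>2$. If $u\in W^{1,p}(\Omega)$ solves \eqref{eq}, then $V=|Du|^{s-1}Du$ satisfies
$$\|V\|_{W^{1,q}(\Omega')}\le C\big(\|Du\|^s_{L^p(\Omega)}+\|f\|_{L^q(\Omega)}\big)\qquad\text{for }\Omega'\Subset\Omega,$$
with $C$ independent of $u$ and $f$.
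\end{lem}

The proof is given in Section 5.1.

\begin{proof}[Proof of Theorem \ref{thm:hess}]
Here $s=1$, so the first assertion is contained in Lemma \ref{local}. The function $U(x_1,x_2)$ has $|D^2U|\ge c(x_1^2+x_2^2)^{(\gamma-1)/2}$, so it is not in $W^{2,q_*}_{\rm loc}(\R^n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Testing \eqref{eq} with $u$, or with $u$ minus its mean, gives $\|Du\|_{L^p(\Omega)}^{p-1}\le C\|f\|_{L^q(\Omega)}$. So Lemma \ref{local} controls $V=|Du|^{p-2}Du$ in the interior.

Near a boundary point, write $\Omega=\{x_n>\chi(x')\}$ and $\mathbf n=(-D\chi,1)$. Since $q>n$, the space $W^{1-1/q,q}(\R^{n-1})$ is an algebra. The trace theorem thus provides, locally, a map $\Theta\in W^{2,q}(\R^n_+)\subset C^1$ with
$$\Theta(y',0)=(y',\chi(y')),\qquad\partial_n\Theta(y',0)=A(y',\chi(y'))\,\mathbf n(y').$$
As $A\mathbf n\cdot\mathbf n>0$, $\Theta$ maps a small half-ball diffeomorphically onto a one-sided neighbourhood of the boundary point. The function $\tilde u=u\circ\Theta$ solves $\mathcal L_{\tilde A,p}\tilde u=\tilde f$, where
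$$\tilde A=|\det D\Theta|^{2/p}(D\Theta)^{-1}(A\circ\Theta)(D\Theta)^{-T}\in W^{1,q},\qquad\tilde f=|\det D\Theta|\,f\circ\Theta .$$
By the choice of $\partial_n\Theta$, the vector $\tilde Ae_n$ is parallel to $e_n$ on $\{y_n=0\}$. Let $J$ be the reflection in this hyperplane. The extension $\tilde A(Jy)=J\tilde A(y)J$ is then continuous, hence in $W^{1,q}$. Extend $\tilde u$ and $\tilde f$ oddly in the Dirichlet case and evenly in the Neumann case. We obtain a weak solution in a ball, to which Lemma \ref{local} applies.

Both fields in \eqref{main}, composed with $\Theta$, are functions of $|D\tilde u|^{p-2}D\tilde u$, $D\Theta$ and $A\circ\Theta$. These functions are homogeneous of degree one in the first argument and smooth where it is nonzero, hence locally Lipschitz. The chain rule, the embedding $W^{1,q}\subset L^\infty$ and a finite covering now give \eqref{main}.

\medskip\noindent{\bf Sharpness.} We may assume $q_*>n$. Let $u$ solve $-\dv(|Du|^{p-2}Du)=x_1x_2$ in $B_1$ with either boundary condition, and with mean zero in the Neumann case. By uniqueness, $u$ is odd in $x_1$ and in $x_2$. In particular $Du=0$ on $E=\{x_1=x_2=0\}$. Let $D=B_1\cap\{x_1>0,x_2>0\}$. Testing with $u_-\mathbf 1_D$ shows that $u\ge0$ in $D$, and then $u>0$ in $D$ by the strong minimum principle.

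Let $v$ be $p$-harmonic in $D\cap B_{1/2}$ with boundary values $u$, so that $0<v\le u$. By the boundary Harnack inequality of Lewis--Nystr\"om \cite{LN}, two positive $p$-harmonic functions that vanish continuously on a portion of a Lipschitz boundary are locally comparable there. Hence $u\ge v\ge cU$ in $D\cap B_{2r_0}$ for some $r_0>0$. It follows that $\sup_{B_r(z)}|V|\ge cr^{s\gamma}$ for $z\in E\cap B_{r_0}$ and $r<r_0$, while $V(z)=0$.

Suppose that $V\in W^{1,q_*}(B_1)$. Morrey's inequality gives
$$\int_{B_r(z)}|DV|^{q_*}\ge cr^{\,n-q_*(1-s\gamma)}=cr^{n-2}.$$
There are at least $cr^{2-n}$ disjoint such balls. So the integral of $|DV|^{q_*}$ over the $r$-neighbourhood of $E$ does not tend to $0$ with $r$, which is absurd.
\end{proof}

\subsection{Proof of Lemma \ref{local}}

By homogeneity we may assume $\|Du\|^s_{L^p(\Omega)}+\|f\|_{L^q(\Omega)}=1$. Fix $q_0\in(n,q)$. Cubes are closed and parallel to the axes, $\ell(Q)$ is the side of $Q$, and $\lambda Q$ is its concentric dilate. The matrix $A$ is locally H\"older continuous. So the classical gradient estimate (see \cite{Li,KM}) applies: for some $\beta>0$, after rescaling to $\ell(Q)=1$,
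\begin{equation}\label{C1b}
\|Du\|_{C^\beta(\frac52Q)}\le C\big(\|Du\|_{L^p(3Q)}+\|f\|_{L^{q_0}(3Q)}^{1/(p-1)}\big).
\end{equation}
In particular $|Du|\le C$ locally. It suffices to estimate $DV$ on a cube $Q_0$ that meets $\Omega'$ and has a small side $\ell_0$, independent of $u$ and $f$. For a cube $Q$ put
$$t_Q=\max_{3Q}|Du|,\qquad b_Q=\frac{t_Q^s}{\ell(Q)},\qquad F_Q=\ell(Q)^{1-n/q_0}\|f\|_{L^{q_0}(3Q)} .$$
Call $Q$ \emph{regular} if
$$\min_{3Q}|Du|\ge\max\big\{\tfrac12t_Q,\ F_Q^{1/(p-1)}\big\},$$
and \emph{singular} otherwise. Clearly,
\begin{equation}\label{mono}
\text{if $Q$ is regular and $3Q'\subset3Q$, then $Q'$ is regular.}
\end{equation}
Let $M\ge2$ be an integer and $K\ge1$, both to be chosen. Form a grid by repeatedly dividing $Q_0$ into $M^n$ equal children. A child $Q$ of $P$ satisfies $b_Q\le Mb_P$. For a grid cube $Q$, let $g_Q$ be the maximum of $(\avint_{3P}|f|^{q_0})^{1/q_0}$ over the grid cubes $P\supset Q$. Then
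$$g_Q\le g:=(\mathcal M|f|^{q_0})^{1/q_0}\quad\text{on }3Q,\qquad\|g\|_{L^q}\le C,$$
where $\mathcal M$ is the uncentred maximal operator. A singular grid cube is called \emph{free} if $b_Q>Kg_Q$. If $p>2$, every singular grid cube is free.

\medskip\noindent{\bf Step 1: the children of a free cube.} We can choose $M$, and then $K$ and $\ell_0$, so that every free cube $Q$ satisfies
\begin{equation}\label{step}
\sum_{Q'\text{ singular child of }Q}|Q'|\,b_{Q'}^q\le\tfrac12|Q|\,b_Q^q .
\end{equation}
To see this, rescale so that $\ell(Q)=t_Q=1$. Then $F_Q\le3/K$. Fix $M$, and suppose that \eqref{step} fails along a sequence with $K\to\infty$ and $\ell_0\to0$. By \eqref{C1b}, a subsequence converges in $C^1(\frac52Q)$, up to additive constants, to a solution $h$ of $\mathcal L_{A_0,p}h=0$. Here $A_0$ is a constant matrix in $\mathcal E_L$ and $|Dh|\le1$. We may assume that the family of singular children is the same along the subsequence.

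Each child $Q'$ in this family satisfies $\min_{3Q'}|Dh|\le\frac12\max_{3Q'}|Dh|$, and so $|Dh|\le2\osc_{3Q'}Dh$ on $3Q'$. The function $h(\sqrt{A_0}\,\cdot)$ is $p$-harmonic. Cover $A_0^{-1/2}Q$ by boundedly many balls whose doubles lie in $A_0^{-1/2}(2Q)$. In each of them we apply Theorem \ref{thm:pack}, with $\Lambda=\Lambda(L)$ and $\rho$ comparable to $1/M$, to the images of the centres of these children, split into boundedly many separated sets. For large $M$ this gives
$$\tfrac12\le\sum_{Q'}M^{q-n}\max_{3Q'}|Dh|^{sq}\le C(n,p,q,L)M^{-\delta},$$
which is false once $M$ is large enough.

\medskip\noindent{\bf Step 2: the sum over free cubes.} Call a free cube $Q\ne Q_0$ \emph{initial} if its parent $P$ is not free. By \eqref{mono}, $P$ is singular. So this only happens when $p<2$, and
$$b_P\le Kg_P\le Kg_Q<b_Q\le MKg_P .$$
Thus $t_P\le Ct_Q$ and $F_P\le Ct_Q^{p-1}$. By \eqref{C1b}, $[Du]_{C^\beta(\frac52P)}\le Ct_Q\ell(Q)^{-\beta}$. Let $E_Q$ be the cube of side $\kappa\ell(Q)$ centred at a point of $3Q\subset2P$ where $|Du|=t_Q$. If the constant $\kappa$ is small enough, $E_Q$ is regular and lies in $3P$. In particular $b_Q\le MKg$ on $E_Q$.

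The cubes $E_Q$ have bounded overlap. Indeed, suppose that $E_Q$ meets $E_{Q'}$ and $\ell(Q')\le\kappa\ell(Q)/4$. Then $3Q'\subset3E_Q$, so $Q'$ is regular by \eqref{mono}, which it is not. Therefore
$$\sum_{Q\text{ initial}}|Q|\,b_Q^q\le C\sum_{Q\text{ initial}}\int_{E_Q}g^q\le C .$$
Every free cube is $Q_0$, or is initial, or is a singular child of a free cube. Summing \eqref{step} generation by generation, we obtain
\begin{equation}\label{free}
\sum_{Q\text{ free}}|Q|\,b_Q^q\le2|Q_0|\,b_{Q_0}^q+2\sum_{Q\text{ initial}}|Q|\,b_Q^q\le C .
\end{equation}

\noindent{\bf Step 3: the regular cubes.} Let $\mathcal R$ be the family of maximal regular grid cubes. They have disjoint interiors and cover $Q_0\cap\{Du\ne0\}$. If the parent $P$ of $Q\in\mathcal R$ is free, we use $b_Q\le Mb_P$ and \eqref{free}. If it is not free, then $b_Q\le MKg$ on $Q$. Hence $\sum_{Q\in\mathcal R}|Q|\,b_Q^q\le C$.

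The cubes $2Q$, $Q\in\mathcal R$, have bounded overlap. Indeed, if $2Q$ meets $2Q'$ and the parent $P'$ of $Q'\in\mathcal R$ has $\ell(P')\le\ell(Q)/6$, then $3P'\subset3Q$. By \eqref{mono}, this contradicts the maximality of $Q'$.

Let $Q\in\mathcal R$ with $t_Q>0$, and rescale so that $\ell(Q)=t_Q=1$. Then $\frac12\le|Du|\le1$ in $3Q$, and \eqref{C1b} bounds $Du$ in $C^\beta(\frac52Q)$. By difference quotients, $u$ is locally in $W^{2,2}$ there. It solves a uniformly elliptic nondivergence equation with uniformly H\"older coefficients and right side bounded by $C(|f|+|DA|)$. We apply the linear $W^{2,q}$ estimate \cite[Chapter 9]{GT}, scale back, and use $t_Q\le C$:
$$\int_Q|DV|^q\le C|Q|\,b_Q^q+C\int_{2Q}\big(|f|^q+|DA|^q\big).$$
Summation over $\mathcal R$ gives $\int_{Q_0\cap\{V\ne0\}}|DV|^q\le C$. The lemma now follows from (F). \qed

\appendix
\section{Proof of Lemma \ref{matrix}}

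Write $e=Hy/|Hy|$, so that $\vartheta_H=\langle He,e\rangle$. A direct computation gives
$$Hy\cdot D\vartheta_H=2v,\qquad v:=|He|^2-\langle He,e\rangle^2 .$$
Since $\ker H$ has codimension at least $2$, we have $\vartheta_H\in W^{1,1}_{\rm loc}$. Also $H:D^2\psi=-\dv(\phi Hy)$. Hence $a(H)=2\int\phi v$. As $v$ is homogeneous of degree $0$, we may replace $\phi$ by the standard Gaussian density. Integrating by parts once more and using $\tr H=0$, we obtain
\begin{equation}\label{aH}
a(H)=2\,\mathbb E\,v=\mathbb E\big[\vartheta_H\langle Hy,y\rangle\big].
\end{equation}
By dominated convergence, $a$ is continuous on the compact set $\{\tr H=0,\ |H|=1\}$.

\medskip\noindent{\it Rank $2$.} The nonzero eigenvalues are $\pm1/\sqrt2$. So $v=\frac12\sin^22\omega$, where $\omega$ is the polar angle in the range of $H$, and $a(H)=\frac12$.

\medskip\noindent{\it Rank $k\ge4$.} In an eigenbasis, $v$ is the variance of the eigenvalues $\lambda_i$ under the weights $e_i^2$. It is positive a.e., because $H$ has eigenvalues of both signs. If the rank is at least $3$, then
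$$v\le\tfrac14(\lambda_{\max}-\lambda_{\min})^2\le\tfrac12(\lambda_{\max}^2+\lambda_{\min}^2)<\tfrac12 .$$
So $0<a(H)<1$ for all $H$. By compactness, $|4a(H)-2|\le2-\delta_0$ for some $\delta_0(n)>0$.

\medskip\noindent{\it Rank $3$.} By \eqref{aH} we may take $n=3$. Let $\langle\cdot\rangle$ denote the mean over $\mathbb S^2$. From $\sum\lambda_i=0$ and $\sum\lambda_i^2=1$ we get
$$\lambda_i^2\le\tfrac23,\qquad\tr H^4=\tfrac12,\qquad t:=(\tr H^3)^2=9(\det H)^2\le\tfrac16 .$$
Write $a=a(H)$ and $Q=Hy\cdot y$. Then \eqref{aH} reads $a=2\langle v\rangle=3\langle\vartheta_HQ\rangle$. Since $\langle Q^2\rangle=\frac2{15}$, the Cauchy--Schwarz inequality gives $\langle\vartheta_H^2\rangle\ge\frac56a^2$. Hence $a\le\frac43-\frac53a^2$, and so $a<\frac23$.

For the lower bound, write $v=N/R^2$ with
$$R=\sum_i\lambda_i^2y_i^2,\qquad N=\sum_{i<j}c_{ij}y_i^2y_j^2,\qquad c_{ij}=\lambda_i^2\lambda_j^2(\lambda_i-\lambda_j)^2 .$$
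Let $l$ denote the index different from $i$ and $j$. Then $\sum c_{ij}=\frac12-t$ and $\sum c_{ij}\lambda_l^2=3(\det H)^2=\frac t3$. The moments $\langle y_1^2y_2^2\rangle=\frac1{15}$, $\langle y_1^4y_2^2\rangle=\frac1{35}$ and $\langle y_1^2y_2^2y_3^2\rangle=\frac1{105}$ give
$$\langle N\rangle=\frac{1-2t}{30},\qquad\langle NR\rangle=\frac1{105}\sum_{i<j}c_{ij}(3-2\lambda_l^2)\le\frac37\Big(1-\frac{4t}9\Big)\langle N\rangle .$$
By Jensen's inequality,
$$a\ge\frac{2\langle N\rangle^3}{\langle NR\rangle^2}\ge\frac{49}{135}(1-2t)\Big(1+\frac{8t}9\Big)\ge\frac{49}{135}\cdot\frac{62}{81}>\frac{11}{40}.$$
Thus $|4a-2|\le\frac9{10}$, and the lemma holds once $\delta_0\le\frac1{10}$. \qed

\end{document}
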